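# Integrable deformations of semi-Hamiltonian systems: a classification at nonzero dispersion and a counterexample to Hodge universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every semi-Hamiltonian system of hydrodynamic type, with any number of components, has integrable dispersive deformations. We classify those with nonvanishing dispersion to all orders, assuming no Hamiltonian, bi-Hamiltonian or tau structure. The dispersion relations along the coordinate axes are complete invariants, and they are free apart from a parity condition. In the scalar case this proves the conjectures of Arsie, Lorenzoni and Moro at nonzero dispersion. At zero dispersion we construct large families of nontrivial tau-symmetric Hamiltonian deformations of the Riemann hierarchy. They disprove the Hodge universality conjecture of Dubrovin, Liu, Yang and Zhang in its remaining case.

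## 1. Introduction

### 1.1. Setting

Let $\mathcal A=\mathbb C[u^i_k:1\le i\le N,\ k\ge0]$, with $u^i=u^i_0$, $\partial u^i_k=u^i_{k+1}$ and $\partial_i=\partial/\partial u^i$. We use three gradings: $u^i_k$ has *degree* $k$, *length* $1$ and *weight* $k+2$.

Let $\hat{\mathcal A}$ be the completion by weight. Its elements are series of differential polynomials of increasing degree with coefficients in $\mathbb C[[u]]$. The usual parameter $\varepsilon$ only records the degree, so we mostly omit it. Let $I$ be the closed ideal generated by the $u^i_k$ with $k\ge1$.

An *evolutionary field* is a continuous derivation $X$ commuting with $\partial$. We identify it with its components $X^i=X(u^i)$. It is a *flow* if all $X^i\in I$, and then its part of degree one is its *dispersionless limit*. A *Miura transformation* is a continuous automorphism that commutes with $\partial$ and is the identity modulo $I$.

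A *semi-Hamiltonian system* is given by series $\Gamma_{ij}\in\mathbb C[[u]]$, $i\ne j$, such that
$$\partial_k\Gamma_{ij}=\Gamma_{ij}\Gamma_{jk}+\Gamma_{ik}\Gamma_{kj}-\Gamma_{ij}\Gamma_{ik}\qquad(i,j,k\text{ distinct}).\tag{1}$$
Its commuting flows are $u^i_t=v^i(u)u^i_x$, where
$$\partial_jv^i=\Gamma_{ij}(v^j-v^i)\qquad(i\ne j).\tag{2}$$
Solutions of (2) correspond bijectively to the restrictions of each $v^k$ to the $u^k$-axis [Ts]. Let $v_{i,n}$ be the solution with restrictions $\delta_{ik}(u^i)^n$. For $N=1$ we get the Riemann hierarchy $u_t=u^nu_x$.

**Definition.** A *deformation* of $\Gamma$ is a family of pairwise commuting flows $X_{i,n}$ ($1\le i\le N$, $n\ge0$) whose dispersionless limits have velocities $v_{i,n}$.

The *symbol* of a flow $X$ is the matrix $\sum_k(\partial X^i/\partial u^j_k)\,\xi^k$ modulo $I$. Commuting flows have commuting symbols, and a Miura transformation conjugates symbols by a matrix $1+O(\xi)$. The flow $\sum_k kX_{k,0}$ has distinct velocities at $u=0$. Hence a single matrix $1+O(\xi)$ diagonalizes all the symbols of a deformation.

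The eigenvalues $\omega^i_X(u,\xi)=v^i\xi+O(\xi^2)$ are the dispersion relations of $X$ at constant solutions. Define the Miura invariants
$$\Lambda_i=\xi^{-1}\,\omega^i_{X_{i,1}}\Big|_{u^i\text{-axis}}=u^i+\sum_{k\ge1}c_{i,k}(u^i)\,\xi^k .$$
For $N=1$ this means that $X_1=uu_1+\sum_k c_k(u)u_{k+1}$ modulo $I^2$, so $\Lambda$ is the *quasilinear part* of the equation.

A deformation is of **KdV type** if $c_{i,1}(0)=0$ and $c_{i,2}(0)\neq0$ for all $i$. That is, at the base point there is no viscosity and the dispersion is nonzero.

### 1.2. Previous results

**Systems.** Deformations of a semisimple *bi-Hamiltonian* structure are classified by $N$ functions of one variable, the central invariants. Uniqueness is due to Dubrovin, Liu and Zhang [DLZ1], and existence to Carlet, Posthuma and Shadrin [CPS]. Carlet, Kramer and Shadrin gave a unified proof [CKS].

Without a Poisson pencil, families of deformations were constructed for semisimple flat F-manifolds [ABLR] and Frobenius manifolds [LRYZ]. Arsie and Lorenzoni introduced the invariants $\omega^i_X$. From two-component computations to order $\varepsilon^2$, they conjectured that these invariants label integrable deformations ([AL]; see [ABLR, §3.3]).

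**Scalar equations.** Arsie, Lorenzoni and Moro conjectured that integrable equations with the same quasilinear part are Miura equivalent. They also conjectured that for dispersive conservation laws the odd coefficients $c_k$ vanish and the even ones are independent [ALM1, Conjectures 1.1 and 3.5]. Their computations reach order $\varepsilon^{12}$. For viscous equations, two functional parameters were conjectured in [LZ], and one for conservation laws in [ALM2].

**Hodge universality.** Dubrovin, Liu, Yang and Zhang conjectured that every nontrivial tau-symmetric Hamiltonian deformation of the Riemann hierarchy is equivalent to a Hodge hierarchy. In particular, those with $c_2=0$ should be trivial ([DLYZ, Conjectures 1.7 and 6.1]; see [BR, Conjecture 3.7]). Building on [BR], Hernández Iglesias proved universality for $c_2\ne0$ [HI]. That paper does not treat $c_2=0$.

### 1.3. New results

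**Theorem A.** *Let $\Gamma$ be any semi-Hamiltonian system with $N\geq 1$ components. The invariants $(\Lambda_1,\dots,\Lambda_N)$ give a bijection from Miura classes of deformations of $\Gamma$ of KdV type onto the set of all tuples*
$$\Lambda_i=u^i+\sum_{g\ge1}c_{i,2g}(u^i)\,\xi^{2g},\qquad c_{i,2g}\in\mathbb C[[u^i]],\quad c_{i,2}(0)\ne0 .$$
*After rescaling the $u^i$, every class contains a reciprocal transform of $N$ uncoupled KdV hierarchies, which is even in $\varepsilon$. For $N=1$, every class contains a hierarchy of conservation laws.*

Write $\mathsf p(n)$ for the number of partitions of $n$.

**Theorem B.** *For every $g\ge9$ there is a family of pairwise Miura-inequivalent tau-symmetric Hamiltonian deformations of the Riemann hierarchy, parametrized by a vector space of dimension $\sum_{0\le n\le g/3-3}\mathsf p(n)$. All of them have Poisson operator $\partial$, are trivial modulo $\varepsilon^{2g}$, and have $\Lambda=u$. The family contains the Riemann hierarchy and a nontrivial member with first Hamiltonian*
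$$\int\Big(\frac{u^3}6+\varepsilon^{2g}u_{xx}^{\,g}+O(\varepsilon^{4g})\Big)dx .$$

Hodge hierarchies have $c_2\neq0$, so the Hodge universality conjecture as stated is false. So is Conjecture 1.1 of [ALM1] if no nondegeneracy is assumed.

**Theorem C.** *For $N=1$, the pair $(c_1,c_2)$ gives a bijection from Miura classes of deformations with $c_1(0)\ne0$ onto the pairs in $\mathbb C[[u]]^2$ with $c_1(0)\ne0$.*

For conservation laws, $c_1$ determines $c_2$ [ALM1, Theorem 3.1]. Thus an integrable viscous conservation law is determined up to equivalence by its viscous central invariant, as conjectured. By Theorems A and C, Conjecture 1.1 of [ALM1] holds whenever $(c_1(0),c_2(0))\ne(0,0)$.

As in [BR, HI], coefficients are formal power series in $u$. We make no convergence claims.

*Remark (not used below).* The $c_{i,2g}$ extend the central invariants $c_i$ of [CKS]. A deformed semisimple pencil gives a deformation in our sense [DLZ3]. The symbol of its recursion operator has eigenvalues $\lambda_i=u^i+3f^ic_i\xi^2+\cdots$, where $f^i$ is the first metric [DLZ2]. Invariance of this operator under a flow gives $\partial_\xi\lambda_i\,\partial_i\omega^i=\partial_i\lambda_i\,(\partial_\xi\omega^i-v^i)$. Hence $c_{i,1}=0$ and $c_{i,2}=2f^ic_i$ on the axis.

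**Sources of the methods.** Expansion around KdV by weight comes from normal form theory [KM] and is also used in [HI]. Section 4 uses the Gelfand–Dikii symbolic calculus as in [SW, HI], and formal symmetries as in [MSS]. The transformations of §3 change all the times at once. They are analogous to the generalized $T\bar T$ deformations of [SZ]; see [BT] for a reciprocal transformation of $x$ alone in a related setting. Section 6 uses the hodograph transformation that underlies quasi-triviality [LZ].

## 2. Leading terms

Normalize the KdV flows by $K_0=u_1$ and $K_{n+1}=(\partial^2+u+\frac12u_1\partial^{-1})K_n$. Thus $K_1=u_3+\frac32uu_1$. As a derivation, $K_n$ has weight $2n+1$. Its linear part is $u_{2n+1}$, and its dispersionless limit is $\kappa_nu^nu_1$ with $\kappa_n=\binom{n+1/2}{n}>0$. Its symbol $\omega_n(u,\xi)$ satisfies
$$\omega_0=\xi,\qquad\omega_{n+1}=(\xi^2+u)\,\omega_n+\frac{\kappa_n}{2n+2}\,u^{n+1}\xi .\tag{3}$$
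By induction, $\omega_n$ is the polynomial part of $(\xi^2+u)^{n+1/2}$ at $\xi=\infty$.

We use two classical facts [KMGZ, SW].

* **(K1)** The $K_n$ commute, and they span the polynomial evolutionary fields commuting with $K_1$.
* **(K2)** Modulo total derivatives, the polynomial conserved densities of $K_1$ have a basis $h_p$, $p\ge0$, with $h_p$ of weight $2p$ and $h_p\equiv u^p \bmod I$. They are conserved by all $K_n$. The first four are $1$, $u$, $u^2$ and $u^3-2u_1^2$.

For $p\geq1$, define the homogeneous polynomial $\eta_p(K_n)$ by $\partial\eta_p(K_n)=K_n(h_p)$. Put $\eta_0(K_n)=\delta_{n0}$. Each $\eta_p$ is a *closed form*, meaning that $K_l\,\eta_p(K_n)=K_n\,\eta_p(K_l)$. Comparing terms of degree one gives
$$\eta_p(K_0)\equiv u^p,\qquad\eta_p(K_1)\equiv\frac{3p}{2p+2}\,u^{p+1}\pmod I.\tag{4}$$

For $N$ components, let $\mathcal A_i=\mathbb C[u^i_0,u^i_1,\dots]$. Let $K_{i,n}$ act as $K_n$ on $\mathcal A_i$ and as zero on the other factors. Let $\mathfrak k_i$ be the span of the $K_{i,n}$, and put $\mathfrak k=\bigoplus\mathfrak k_i$. Note that $\partial=\sum_i K_{i,0}$. Let $\eta_{i,p}$ equal $\eta_p$ on $\mathfrak k_i$ and zero on the other summands. Greek indices denote pairs $(i,n)$.

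Substituting $u^i=\mu_i\tilde u^i$ replaces $c_{i,2}(0)$ by $c_{i,2}(0)/\mu_i$. So in proving Theorem A we may assume that $c_{i,2}(0)=2/3$ for all $i$.

**Lemma 1.** *For such a deformation of KdV type, $\kappa_nX_{i,n}=K_{i,n}+(\text{higher weight})$ and $\sum_iX_{i,0}=\partial$.*

*Proof.* By (2), the lowest-order part of $v^k_{i,n}$ depends only on $u^k$. Hence $v^k_{i,n}=\delta_{ik}(u^i)^n+O(u^{n+1})$. This gives the first claim for $n=0$.

Miura transformations do not change terms of lowest weight. After a linear one with constant coefficients, the linear parts of all the flows are diagonal.

Take $X=X_{i,1}$ and $Y=X_{j,1}$ with $i\ne j$. Substitute $u^j=y_1e^{ax}+y_2e^{bx}$ and $u^k=0$ for $k\neq j$, and take the coefficient of $y_1y_2e^{(a+b)x}$ in $[X,Y]^j=0$. This gives $\Delta_XQ_Y=\Delta_YQ_X$, where $Q_X,Q_Y$ are the corresponding coefficients of $X^j,Y^j$, and
$$\Delta_X=\omega^j_X(0,a)+\omega^j_X(0,b)-\omega^j_X(0,a+b).$$
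Here $Q_Y=a+b+\cdots$, the series $Q_X$ has order at least $2$, and $\Delta_Y$ has order $3$. So $\omega^j_X(0,\xi)=O(\xi^4)$. This gives the first claim for $n=1$.

Now take any nonzero flow commuting with the deformation. Its lowest-weight part commutes with every $K_{i,0}$, so the $j$-th component of that part lies in $\mathcal A_j$. It also commutes with every $K_{i,1}$, so it lies in $\mathfrak k$ by (K1). Nonzero elements of $\mathfrak k$ have nonzero dispersionless limits. Hence the flow has a nonzero dispersionless limit, which determines its lowest-weight part. Apply this to $X_{i,n}$, and to $\sum_i X_{i,0}-\partial$, whose limit is zero. ∎

## 3. Reciprocal transforms of KdV

### 3.1. Construction

Introduce parameters $s^{j,n}_{i,p}$, where either $p\ge1$ and $n\ge0$, or $p=0$, $n\ge1$ and $i=j$. Give $s^{j,n}_{i,p}$ the weight $2(p+n)$. There are finitely many parameters of each weight. Put
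$$M_\alpha^{(j,n)}=\delta_\alpha^{(j,n)}+\sum_{i,p}s^{j,n}_{i,p}\,\eta_{i,p}(K_\alpha),$$
and define derivations $D_\alpha$ by
$$K_\alpha=\sum_\beta M_\alpha^\beta D_\beta .$$
This is the change of times $d\tilde t^{\,\beta}=\sum_\alpha M_\alpha^\beta\,dt^\alpha$.

We invert $M$ as a power series in $s$. A monomial of weight $w$ in $s$ contributes to $D_\alpha$ a term whose weight exceeds that of $K_\alpha$ by $w$. We call $w$ the *relative weight* of this term. Thus all series converge in $\hat{\mathcal A}$ for arbitrary complex values of $s$.

Since the $\eta_{i,p}$ are closed, $K_\alpha M^\gamma_\beta=K_\beta M^\gamma_\alpha$. Therefore
$$0=[K_\alpha,K_\beta]=\sum_{\gamma,\delta} M_\alpha^\gamma M_\beta^\delta\,[D_\gamma,D_\delta],$$
and the $D_\alpha$ commute.

Let $\tilde\partial=\sum_iD_{i,0}$. The substitution $\varphi(u^i_k)=\tilde\partial^ku^i$ is the identity up to higher weight, so it is an automorphism. It is the identity modulo $I$, and $\varphi\partial=\tilde\partial\varphi$. Hence
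$$K_\alpha(s)=\varphi^{-1}D_\alpha\varphi$$
are commuting flows with $\sum_iK_{i,0}(s)=\partial$. Only even relative weights occur, so these flows are even in $\varepsilon$.

### 3.2. Symbols

A derivation with values in $I$ acts $\mathbb C[[u]]$-linearly on $I/I^2$. Identify $I/I^2$ with $(\xi\mathbb C[[u,\xi]])^N$ by sending $u^j_k$ to $\xi^k$ in the $j$-th summand. On that summand, $D_\alpha$ and $\tilde\partial$ act as multiplication by
$$\Omega^j_\alpha=\sum_n\big((M^{-1})_\alpha^{(j,n)}\bmod I\big)\,\omega_n(u^j,\xi)\qquad\text{and}\qquad\tilde\xi^j=\sum_k\Omega^j_{k,0}.$$
The map $\varphi$ substitutes $\tilde\xi^j$ for $\xi$. So the symbol of $K_\alpha(s)$ is diagonal, and its entries are determined by
$$\omega^j_\alpha\big(u,\tilde\xi^j(u,\xi)\big)=\Omega^j_\alpha(u,\xi).\tag{5}$$
They are odd in $\xi$.

In particular, the dispersionless limits are commuting diagonal flows. Diagonal flows with velocities $v,\tilde v$ commute exactly when $(v^j-v^i)\partial_j\tilde v^i=(\tilde v^j-\tilde v^i)\partial_jv^i$ for all $i\ne j$ [Ts]. Take for $v$ the velocities of $\sum_k kK_{k,0}(s)$. It follows that all our velocities solve (2) for a unique $\Gamma(s)$. The velocities of the $K_{k,0}(s)$ form an invertible matrix, so cross-differentiating (2) gives (1).

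The velocities of $K_{i,n}(s)$ are $\kappa_n\delta_{ik}(u^i)^n+O(u^{n+1})$. Hence a unique triangular change of basis with constant coefficients turns the $K_\alpha(s)$ into a deformation of $\Gamma(s)$. We denote it by $\mathcal H(s)$. It is of KdV type, with $c_{i,2}(0)=2/3$.

### 3.3. Invariants

**Lemma 2.** *Let $q\ge1$. The polynomials*
$$F_n=u^p\Big(\xi^2+\frac{u}{2p+2}\Big)\omega_n\qquad(0\le n\le q,\ p=q-n),$$
*together with $\omega_{q+1}$, form a basis of the span of the monomials $u^k\xi^{2l+1}$ with $k+l=q+1$.*

*Proof.* The polynomials $b_n=u^{q+1-n}\omega_n$, $0\le n\le q+1$, form a basis. By (3),
$$F_n=b_{n+1}-\frac{2p+1}{2p+2}\,b_n-\frac{\kappa_n}{2n+2}\,b_0 .$$
If a linear functional $\ell$ kills every $F_n$, then by induction each $\ell(b_n)$ is a positive multiple of $\ell(b_0)$. If $\ell$ also kills $b_{q+1}=\omega_{q+1}$, then $\ell=0$. ∎

**Proposition 3.** *Assign to $s$ the restrictions of the $\Gamma_{ji}(s)$ to the $(u^i,u^j)$-planes and the invariants $\Lambda_i$ of $\mathcal H(s)$. This is a bijection onto the set of all such data with $\Lambda_i$ even in $\xi$ and $c_{i,2}(0)=2/3$.*

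*Proof.* By homogeneity, the coefficient of $(u^i)^{p-1}(u^j)^n$ in $\Gamma_{ji}$ is a polynomial in $s$ of weight $2(p+n)$. The coefficient of $(u^i)^k\xi^{2l}$ in $\Lambda_i$ is a polynomial of weight $2(k+l-1)$. The map is therefore triangular, and it suffices to prove that its linear part is invertible in each weight $2q>0$.

Let a dot denote the derivative in $s^{j,n}_{i,p}$ at $s=0$, where $p+n=q$. By (5), only the $j$-th entry of each symbol varies, and
$$\dot\omega^j_\alpha\equiv\omega_n(u^j,\xi)\,\big((u^i)^p\,\partial_\xi\omega^j_\alpha-\eta_{i,p}(K_\alpha)\big)\pmod I.\tag{6}$$

Suppose $i\ne j$. Then (6) vanishes on the $u^j$-axis, so no $\Lambda_k$ varies. The $j$-th velocity of $K_{j,0}(s)$ varies by $\kappa_n(u^i)^p(u^j)^n$. By (2),
$$\dot\Gamma_{ji}=-p\,\kappa_n(u^i)^{p-1}(u^j)^n,$$
and no other $\Gamma_{kl}$ varies.

Suppose $i=j$. Then $\dot\Gamma=0$, and (4) and (6) give $\dot\omega^i_{i,1}=3F_n$. The change of basis subtracts a multiple of $\omega_{q+1}$ to remove the term $u^{q+1}\xi$. So $\xi\dot\Lambda_i\equiv2F_n$ modulo $\mathbb C\,\omega_{q+1}$. By Lemma 2, these $q+1$ variations form a basis of the possible variations of $\Lambda_i$ in weight $2q$. ∎

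## 4. Infinitesimal deformations of KdV

A *cocycle of weight $w$* is a linear map $\gamma:\mathfrak k\to\operatorname{Der}\mathcal A$ that raises weight by $w$ and satisfies
$$[X,\gamma(Y)]=[Y,\gamma(X)].$$
*Coboundaries* are the maps $[\,\cdot\,,Z]$. A cocycle is *normalized* if $\gamma(\partial)=0$, and then its values are evolutionary.

For any derivation $W$, the equation $[\partial,Z]=W$ is solved by $Z(u^i)=0$ and $Z(u^i_{k+1})=\partial Z(u^i_k)-W(u^i_k)$. So every cocycle is cohomologous to a normalized one.

The derivative of $K_\alpha(s)$ in $s^{j,n}_{i,p}$ at $s=0$ is a normalized cocycle. It is cohomologous to $-\eta_{i,p}(\cdot)K_{j,n}$. We call linear combinations of these derivatives *reciprocal cocycles*. A *basis change* is a linear map $\beta:\mathfrak k\to\mathfrak k$ with $\beta(\partial)=0$.

**Proposition 4.** *Every normalized cocycle of weight $w>0$ can be written as*
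$$\gamma=\rho+\beta+[\,\cdot\,,Z],$$
*with all terms of weight $w$. Here $\rho$ is reciprocal, $\beta$ is a basis change, $Z$ is evolutionary, and no $Z^i$ contains a monomial that is a pure power of $u^i$.*

In §§4.1–4.3 we take $N=1$ and write $P_m=\gamma(K_m)$. The condition on $Z$ then says that $Z\in I$.

### 4.1. Resonances

The *polarization* of $u_{k_1}\cdots u_{k_n}$ is $\sum_{\sigma\in S_n}a_{\sigma(1)}^{k_1}\cdots a_{\sigma(n)}^{k_n}$. Polarization identifies polynomials of length $n$ with symmetric polynomials in $a_1,\dots,a_n$. Total derivatives correspond to multiples of $a_1+\dots+a_n$. The bracket with the linear field $u_{2m+1}$ becomes multiplication by
$$\Delta_m=a_1^{2m+1}+\dots+a_n^{2m+1}-(a_1+\dots+a_n)^{2m+1}.$$

Suppose all terms of all $P_m$ have length at least $n\ge2$. Let $Q_m$ be the polarization of the length-$n$ part of $P_m$. The cocycle identity gives
$$\Delta_1Q_m=\Delta_mQ_1 .\tag{7}$$
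So $Q_1$, which has degree $w+5-2n$, determines every $Q_m$. If $\Delta_1$ divides $Q_1$, we can remove all terms of length $n$ by subtracting the coboundary of the field with polarization $Q_1/\Delta_1$.

**For $n\ge4$, $\Delta_1$ always divides $Q_1$.** To see this, put $a_0=-(a_1+\dots+a_n)$. At a common zero of the $\Delta_m$, all odd power sums of $a_0,\dots,a_n$ vanish, so this multiset is invariant under negation. The common zero set thus has dimension at most $\lfloor(n+1)/2\rfloor\le n-2$. Hence the $\Delta_m$ have no common factor, and (7) gives the claim.

In the remaining cases, in terms of elementary symmetric polynomials,
$$\begin{aligned}n=2:&\quad\Delta_1=-3ab(a+b)=-3e_1e_2,\\ n=3:&\quad\Delta_1=-3(a+b)(b+c)(a+c)=3(e_3-e_1e_2).\end{aligned}\tag{8}$$

### 4.2. Even weight

Let $w=2q$, and let $d$ be the dimension of the space of evolutionary fields of weight $w$. A basis change removes the linear part of every $P_m$. Let $\mathcal Z$ be the space of normalized cocycles of weight $w$ without linear terms, filtered by length.

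By §4.1, the $n$-th graded piece of $\mathcal Z$ embeds, through $Q_1$, in the symmetric polynomials of degree $w+5-2n$. The multiples of $\Delta_1$, summed over $n\ge2$, correspond to fields of weight $w$ without linear term. They contribute $d-1$ dimensions.

By (8), the quotient by these multiples is spanned by $e_1^{2q+1}$ when $n=2$. When $n=3$, it is spanned by $e_1^{2q-1-2k}e_2^k$ with $0\le k<q$. There is no further contribution for $n\geq4$. Hence
$$\dim\mathcal Z\le(d-1)+1+q=d+q .$$

Coboundaries of fields of weight $w$ lie in $\mathcal Z$. The map $Z\mapsto[\,\cdot\,,Z]$ is injective by (K1), because $w$ is even. The fields in $I$ form a hyperplane. Therefore normalized cocycles, modulo basis changes and coboundaries of fields in $I$, form a space of dimension at most $q+1$.

For a basis change, the symbol of $\gamma(K_1)$ is a multiple of $\omega_{q+1}$. For the coboundary of a field in $I$ it is zero. For the $q+1$ basic reciprocal cocycles it is $3F_0,\dots,3F_q$. By Lemma 2, these cocycles are independent in the quotient, so they span it.

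### 4.3. Odd weight

We first show that conservation laws survive to first order.

**Lemma 5.** *For all $l,p\ge1$ there is $r\in\mathcal A$ of weight $2p+w$ such that*
$$P_l(h_p)+K_l(r)\in\partial\mathcal A.\tag{9}$$

*Proof.* Work over $\mathbb C[\tau]/(\tau^2)$, where the fields $Y_n=K_n+\tau P_n$ commute. Let $L_n=\sum_k(\partial Y_n/\partial u_k)\partial^k$. Consider the derivation $\nabla=Y_l-[L_l,\cdot\,]$ of the algebra of pseudodifferential operators, with $Y_l$ acting on coefficients. Linearizing $[Y_l,Y_n]=0$ gives
$$\nabla L_n=Y_n(L_l).$$

Assign to $\tau$ the order $-w$. Then $L_n$ has order $2n+1$. It has a root $R=R_0+\tau R_1$ with $R^{2n+1}=L_n$ and $R_0=\partial+\cdots$. This root has order $1$ and invertible principal symbol.

The operator $\nabla L_n=\sum_aR^a(\nabla R)R^{2n-a}$ has order at most $2l+1$. So $\nabla R$ has order at most $2l+1-2n$. For large $n$, the operator $\nabla(R^{2p-1})$ therefore has no $\partial^{-1}$ term. Residues of commutators are total derivatives, so $Y_l(\operatorname{res}R^{2p-1})$ is a total derivative.

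The same argument with $l=1$ shows that $\operatorname{res}R_0^{2p-1}$ is a conserved density of $K_1$. It has weight $2p$. Modulo $I$,
$$R_0\equiv\omega_n^{1/(2n+1)}=(\xi^2+u)^{1/2}\big(1+O(\xi^{-2n-2})\big).$$
So for large $n$ this density is congruent to $\binom{p-1/2}{p}u^p$. By (K2), it is a nonzero multiple of $h_p$ modulo total derivatives. The coefficient of $\tau$ in $Y_l(\operatorname{res}R^{2p-1})$ now gives (9). ∎

Let $w$ be odd. Polynomials of odd weight and length at most $2$ are total derivatives. So we may assume that all terms of $r$ have length at least $3$. We remove the terms of $\gamma$ one length at a time.

*Length 1.* The linear part of $P_l$ is $c\,u_{2l+1+w}$, a derivative of even order. For $p=2$, the quadratic part of (9) says that $2c\,uu_{2l+1+w}$ is a total derivative. Hence $c=0$.

*Length 2.* Now $Q=Q_1(a,b)$ has even degree. For $p=1$, the quadratic part of (9) gives $Q(a,-a)=0$. For $p=2$, the cubic part gives
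$$2\big(Q(a,b)+Q(b,c)+Q(a,c)\big)+(a^3+b^3+c^3)\,r_3=0\quad\text{on }a+b+c=0,$$
where $r_3$ is the polarization of the cubic part of $r$. Evaluating at $(a,-a,0)$ gives $Q(a,0)=0$. By (8), $\Delta_1$ divides $Q$, so a coboundary removes the terms of length $2$.

*Length 3.* Apply Lemma 5 to the new cocycle, with $l=1$ and $p=2,3$. The cubic part of (9) says that $(a^3+b^3+c^3)r_3=0$ on $a+b+c=0$. So the cubic part of $r$ is a total derivative, and we discard it.

Now $Q=Q_1(a,b,c)$ has even degree, so $\phi(a,b)=Q(a,b,-b)$ is even in $a$. Evaluate the quartic part of (9) at $(a,-a,b,-b)$, where the contribution of $r$ vanishes. For $p=2$ and $p=3$ we obtain
$$\phi(a,b)+\phi(b,a)=0,\qquad a^2\phi(a,b)+b^2\phi(b,a)=0 .$$
Hence $\phi=0$, and $\Delta_1$ divides $Q$ by (8).

All greater lengths are removed by §4.1. The process ends, because $Q_1=0$ once $2n>w+5$. Thus $\gamma=[\,\cdot\,,Z]$, and $Z\in I$ because its weight is odd. This proves Proposition 4 for $N=1$.

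### 4.4. Several components

As a $\mathfrak k$-module, $\operatorname{Der}\mathcal A=\bigoplus_j\operatorname{Der}(\mathcal A_j,\mathcal A)$. Consider a cocycle $\gamma$ with values in the $j$-th summand. Put
$$\mathcal B=\bigotimes_{i\ne j}\mathcal A_i,\qquad\mathfrak k'=\bigoplus_{i\ne j}\mathfrak k_i,\qquad\partial'=\sum_{i\ne j}K_{i,0}.$$
A homogeneous element of this summand is a possibly infinite sum $\sum_bb\,W_b$ over monomials $b\in\mathcal B$, with homogeneous $W_b\in\operatorname{Der}\mathcal A_j$. The algebra $\mathfrak k'$ acts on the $b$, and $\mathfrak k_j$ acts on the $W_b$.

Let $\pi$ be the projection of $\mathcal B$ onto the constants. Since $\ker\partial'=\mathbb C$ on $\mathcal B$, there is a homogeneous linear map $\sigma:\mathcal B\to\mathcal B$ with $\sigma\partial'=1-\pi$. For $X\in\mathfrak k_j$, the cocycle identity for the pair $X,\partial'$ gives
$$(1-\pi)\gamma(X)=[X,\sigma\gamma(\partial')].$$
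After subtracting a coboundary, we may thus assume that $\gamma(\mathfrak k_j)\subset\operatorname{Der}\mathcal A_j$. This restriction is covered by the case $N=1$.

For $Y\in\mathfrak k'$, the cocycle identity now says that $\gamma(Y)$ commutes with $\mathfrak k_j$. By (K1),
$$\gamma(Y)=\sum_n\zeta_n(Y)K_{j,n},$$
where $\zeta_n:\mathfrak k'\to\mathcal B$ is a closed form of weight $w-2n-1$.

The same argument with $\sigma$, applied to one tensor factor of $\mathcal B$ at a time, splits $\zeta_n$ into an exact form $Y\mapsto Y(b)$ and closed forms $\zeta:\mathfrak k_i\to\mathcal A_i$. For such a $\zeta$, the density $\zeta(K_{i,0})$ is conserved. By (K2), we can make it zero by subtracting an exact form and a multiple of some $\eta_{i,p}$. Closedness then forces the remaining form to take constant values.

An exact form contributes the coboundary of $bK_{j,n}$. Nonconstant forms have positive weight, so they occur for only finitely many $n$.

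Consequently, every cocycle of weight $w$ is cohomologous to a reciprocal cocycle plus a linear map $\mathfrak k\to\mathfrak k$. The latter is a basis change plus a combination of the maps $\eta_{j,0}(\cdot)K_{j,w/2}$. So $\gamma=\rho+\beta+[\,\cdot\,,Z]$.

If $\gamma$ is normalized, evaluating on $\partial$ shows that $Z$ is evolutionary. Finally, suppose $Z^i$ contains a pure power of $u^i$. The coboundary of that term is a normalized one-component cocycle, and we rewrite it using the case $N=1$. This proves Proposition 4. ∎

## 5. Proof of Theorem A

Take a deformation of $\Gamma$ of KdV type with $c_{i,2}(0)=2/3$, and put $Y_{i,n}=\kappa_nX_{i,n}$. We show that it is Miura equivalent to some $\mathcal H(s)$.

Suppose that $\sum_iY_{i,0}=\partial$ and that $Y_\alpha-K_\alpha(s)$ has relative weight at least $w$ for all $\alpha$. By Lemma 1, this holds with $w=1$ and $s=0$. Both families commute, so the terms of relative weight $w$ in their difference form a normalized cocycle. Write it as $\gamma=\rho+\beta+[\,\cdot\,,Z]$, as in Proposition 4.

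The values of $\gamma$, $\rho$ and $\beta$ have diagonal dispersionless limits. Let $z^j(u)$ be the degree-zero part of $Z^j$. For $i\ne j$, the degree-one part of $[K_{i,0},Z]^j$ is $(\partial_iz^j)u^i_1$, so it must vanish. Thus $z^j$ depends only on $u^j$, and hence $z^j=0$ by the choice of $Z$.

So $e^Z$ is a Miura transformation. Make three changes:

1. Replace $Y_\alpha$ by $e^ZY_\alpha e^{-Z}$.
2. Replace $Y_\alpha$ by $Y_\alpha-\sum_\delta\beta_\alpha^\delta Y_\delta$, where $\beta(K_\alpha)=\sum_\delta\beta_\alpha^\delta K_\delta$.
3. Add the coefficients of $\rho$ to the parameters $s$ of weight $w$.

The hypothesis now holds with $w+1$. The steps converge in the weight topology.

In the limit, after a Miura transformation, the given flows have the same closed span as the $K_\alpha(s)$. Hence $\Gamma=\Gamma(s)$. An element of this span is determined by its dispersionless limit, so the transformed deformation is $\mathcal H(s)$. In particular, the $\Lambda_i$ are even in $\xi$.

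By (1) and induction on the order of Taylor coefficients, a semi-Hamiltonian system is determined by the restrictions of the $\Gamma_{ij}$ to the $(u^i,u^j)$-planes. So, by Proposition 3, for each $\Gamma$ and each even tuple $(\Lambda_i)$ with $c_{i,2}(0)=2/3$, exactly one $\mathcal H(s)$ deforms $\Gamma$ and has these invariants. This proves both surjectivity and injectivity.

For the last assertion, let $N=1$. Define $\tilde\eta_\beta$ by $\eta_p(K_\alpha)=\sum_\beta M_\alpha^\beta\tilde\eta_\beta$. The computation of §3.1 gives $D_\alpha\tilde\eta_\beta=D_\beta\tilde\eta_\alpha$. Thus $\varphi^{-1}\tilde\eta_0=h_p+(\text{higher weight})$ is a conserved density of $\mathcal H(s)$. A convergent linear combination of these densities is congruent to $u$ modulo $I$. Taking it as the new dependent variable turns every flow into a conservation law. ∎

## 6. Zero dispersion: proof of Theorem B

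We find a range of gradings that is closed under the Poisson bracket and in which all obstructions vanish. This section is independent of §§2–5.

### 6.1. A vanishing theorem

Let $A=\mathbb C[u_1,u_2,\dots]$ and $U(x)=\sum_{k\ge1}u_kx^k/k!$. For $m\geq1$, define a derivation $V_m$ of $A$ by
$$V_mU(x)=U(x)^m\,U'(x).$$
Thus $V_mu_k=0$ for $m>k$, while $V_1u_1=u_1^2$ and $V_1u_2=3u_1u_2$. Setting $V_mu=0$, Taylor's formula shows that the flow $v(u)u_1$ acts as
$$v\,\partial+\sum_{m\ge1}\frac{v^{(m)}(u)}{m!}\,V_m .\tag{10}$$

Let $C=A\otimes\bigwedge[\theta_1,\theta_2,\dots]$, and let $C^p$ be its part with $p$ factors $\theta$. Put
$$d_0=\sum_m\theta_mV_m,\qquad d_1=d_0-\theta_1u_1=u_1\circ d_0\circ u_1^{-1}.$$
Both operators preserve the grading
$$\nu(u_k)=3-k,\qquad\nu(\theta_m)=1-3m .$$
The key point is that $u_1$ and $u_2$ are the only generators with $\nu>0$.

**Lemma 6.** *Both $d_0$ and $d_1$ are differentials. For each of them, $H^p(C)$ vanishes for $p\ge2$ and $\nu\ge0$.*

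*Proof.* Let $x=\sum_{m\ge1}x_my^m$ be the series inverse to $y=U(x)$. Then
$$A[u_1^{-1}]=\mathbb C[x_1^{\pm1},x_2,\dots],\qquad V_m=-\partial/\partial x_m .\tag{11}$$
So $C[u_1^{-1}]$, with either differential, is isomorphic to the algebraic de Rham complex of this ring. Its cohomology vanishes for $p\ge2$. By the long exact sequence, it suffices to show that $H^p(C[u_1^{-1}]/C)=0$ for $p\ge1$ and $\nu\ge0$.

Filter this quotient by the order $a\ge1$ of the pole in $u_1$. Each graded piece is $u_1^{-a}\bar C$, where $\bar C=C/u_1C$ carries the differential induced by $d_0$. Every element has a pole of finite order, and $\nu(u_1^{-a})<0$. It therefore suffices to show that $H^p(\bar C)=0$ for $p\geq1$ and $\nu\ge0$.

A monomial of $\bar C[u_2^{-1}]$ with $\nu\ge0$ contains no negative power of $u_2$. So in this range we may replace $\bar C$ by $\bar C[u_2^{-1}]$.

Since now $u_1=0$, we can adjoin $\sqrt{u_2}$ and solve $z^2=U(x)$ as $x=\sum_{k\ge1}t_kz^k$. Then
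$$\mathbb C[u_2^{\pm1/2},u_3,\dots]=\mathbb C[t_1^{\pm1},t_2,\dots],\qquad V_m=-\partial/\partial t_{2m}.\tag{12}$$
The complex becomes the polynomial de Rham complex in $t_2,t_4,\dots$, which is acyclic for $p\ge1$. The complex $\bar C[u_2^{-1}]$ is its direct summand fixed by $\sqrt{u_2}\mapsto-\sqrt{u_2}$. ∎

### 6.2. The Hamiltonian deformation complex

Extend $\partial$ to $C$ by $\partial\theta_m=(m+1)u_1\theta_{m+1}$. It lowers $\nu$ by $1$. An element of $C^p$ defines an alternating map on $p$-tuples of functions $f_a(u)$ by
$$P\,\theta_{m_1}\cdots\theta_{m_p}\ \longmapsto\ P\,\det\big(f_a^{(m_b+2)}/m_b!\big).$$
This evaluation is injective and commutes with $\partial$. The fact that (10) commutes with $\partial$ reads $d_1\partial=\partial d_0$.

In degree at least $2$, integration by parts reduces each element of $C$, modulo $\partial C$, to monomials whose highest derivative occurs at least twice. A nonzero density of this form is never a total derivative. So in these degrees $C^p/\partial C^p$ embeds in the space of alternating maps with values in local functionals.

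Use the bracket $\{F,G\}=\int\frac{\delta F}{\delta u}\,\partial\frac{\delta G}{\delta u}\,dx$, and put $H_0(f)=\int f(u)\,dx$. The flow of $H_0(f)$ is $f''u_1$. By (10) and $\int v\,\partial P\,dx=-\int v'u_1P\,dx$, the operator $d_1$ induces the Chevalley–Eilenberg differential for the action of these flows on local functionals.

**Lemma 7.** *$H^2(C/\partial C,d_1)$ vanishes in degree at least $2$ and $\nu\ge0$.*

*Proof.* Suppose $Q\in C^2$ is homogeneous and $d_1Q=\partial R$. Then $\partial d_0R=0$, so $d_0R=0$. By Lemma 6, $R=d_0R'$. Then $d_1(Q-\partial R')=0$, and by Lemma 6 again $Q-\partial R'$ is exact. ∎

### 6.3. Construction

Let $J_g$ be the span of the elements
$$u_2^{\,g}\prod_{k\ge1}(t_{2k+1}/t_1)^{m_k},\qquad m_k\geq0,\quad g-3\sum_k km_k\ge9 .$$
The ratio $t_{2k+1}/t_1$ lies in $\mathbb C[u_2^{\pm1},u_3,\dots]$ and has degree $0$ and $\nu=-3k$. So the elements of $J_g$ have degree $2g$ and $\nu\ge9$. In particular, they are polynomials. The dimension of $J_g$ is $\sum_{n\le g/3-3}\mathsf p(n)$.

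Let $G\in J_g$. By (12), $u_1$ divides every $V_mG$. Hence
$$Q_1=d_1(G/u_1)=u_1^{-1}d_0G-2\theta_1G$$
is a *polynomial* cocycle of degree $2g$ with $\nu\ge7$.

We construct $Q_k\in C^1$ of degree $2gk$, with $\nu\ge7$ in every term, such that the functionals
$$H(f)=H_0(f)+\sum_{k\ge1}\varepsilon^{2gk}H_k(f),\qquad H_k(f)=\int Q_k(f)\,dx,$$
commute for all $f$. At order $k$, the condition is
$$\int(d_1Q_k)(f_1,f_2)\,dx=\sum_{0<l<k}\{H_l(f_1),H_{k-l}(f_2)\}.\tag{13}$$

This holds for $k=1$. Suppose it holds below $k$. By the Jacobi identity, the right side of (13) is a 2-cocycle. It is represented by an element of $C^2$ of degree $2gk+1$. The operator $\delta/\delta u$ lowers $\nu$ by $3$, so every term of this element has
$$\nu\ge(7-3)+(7-3)-1=7 .$$
Lemma 7 provides $Q_k$, and the induction continues. For $G=0$ we take all $Q_k=0$.

*Tau-symmetry.* Put $\bar h_n=H(u^{n+2}/(n+2)!)$. The corrections involve only third and higher derivatives of $f$, and their coefficients do not depend on $u$. So
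$$\bar h_{-1}=\int u\,dx,\qquad\bar h_0=\int\frac{u^2}2\,dx,\qquad\frac{\partial\bar h_n}{\partial u}=\bar h_{n-1}.$$
Hence $\delta\bar h_n/\delta u$ is a density of $\bar h_{n-1}$. The flows $u_{t_n}=\partial(\delta\bar h_n/\delta u)$ commute, which gives
$$\partial_{t_m}\frac{\delta\bar h_n}{\delta u}=\partial_{t_n}\frac{\delta\bar h_m}{\delta u}.$$
This is tau-symmetry in the sense of [DLYZ] and [BR, Definition 3.2].

*Dispersion.* The coefficient of each $\theta_m$ in $Q_k$ has $\nu\geq 9$, so it lies in $I^3$. The corrections to the flows therefore lie in $I^2$, and $\Lambda=u$.

*The example.* For $G=u_2^g/(3g-2)$, the coefficient of $\theta_1$ in $Q_1$ is $u_2^g$. So $\bar h_1$ has the form stated in Theorem B.

### 6.4. Inequivalence

Let $W_G$ be the evolutionary field $\partial\frac{\delta}{\delta u}(G/u_1)$. Since $H_1(f)=\{\int G/u_1\,dx,\,H_0(f)\}$, the first correction to the flow $f''u_1$ is $[f''u_1,W_G]$.

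By (10) and (11), a field in $\mathbb C[[u]][u_1^{\pm1},u_2,\dots]$ that commutes with all Riemann flows has the form $c(u)u_1$.

Suppose a Miura transformation carries the hierarchy of $G'$ to that of $G''$, and put $G=G'-G''$. Write the transformation as $e^Z$, where $Z=\sum_{k\ge1}Z_k$ and $Z_k$ has degree $k$. Composing with the exponential of the flow of a suitable $H(f)$, $f\in\mathbb C[[u]]$, we may assume that $Z_1=0$. The previous paragraph then gives successively $Z_k=0$ for $k<2g$, and $Z_{2g}=\pm W_G$.

Thus $W_G$ is a polynomial. Since $\partial$ raises the order of any pole in $u_1$, the expression $E=\frac{\delta}{\delta u}(G/u_1)$ is also a polynomial.

Evaluate on a polynomial $U(x)=\sum_{k=2}^{2g}u_kx^k/k!$ with $u_2\neq0$. Then
$$\operatorname{Res}_{x=0}\frac{G(U'',U''',\dots)}{U'}\,dx=\frac{G}{u_2}.$$
Integrating by parts, the derivative of the left side in $u_k$ is $\operatorname{Res}_{x=0}E[U]\,\frac{x^k}{k!}\,dx$, which is zero. So $G/u_2$ is constant. It has degree $2g-2>0$, so $G=0$. This proves Theorem B. ∎

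## 7. The viscous case: proof of Theorem C

We repeat the argument of §§2–5 with the Burgers hierarchy. Give $u_k$ the weight $k+1$, and rescale so that $c_1(0)=1/2$. Put
$$K_n=\partial(\partial+u)^nu,\qquad\omega_n=(\xi+u)^{n+1}-u^{n+1}.$$
The $K_n$ commute and have weight $n+1$, linear part $u_{n+1}$ and symbol $\omega_n$.

The multipliers of §4.1 become $\Delta_m=\sum_i a_i^{m+1}-(\sum_i a_i)^{m+1}$. Since $\Delta_1\ne0$ in length at least $2$, a homogeneous symmetry of $K_1$ of positive weight is determined by its linear part. It is therefore a multiple of some $K_n$. We have $2X_1=K_1+(\text{higher weight})$ by definition. The last paragraph of the proof of Lemma 1 then gives $(n+1)X_n=K_n+(\text{higher weight})$ and $X_0=\partial$.

Apply §3.1 with the two closed forms $\eta_0(K_n)=\delta_{n0}$ and $\eta_1(K_n)=(\partial+u)^nu$. In each weight $w\ge1$ there are two parameters, attached to $\eta_0(\cdot)K_w$ and $\eta_1(\cdot)K_{w-1}$. By (6), they vary $\omega_1$ by
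$$2(\xi+u)\,\omega_w\qquad\text{and}\qquad u(2\xi+u)\,\omega_{w-1}.$$

These two polynomials and $\omega_{w+1}$ are independent modulo $\xi^4$. Indeed, with $u=1$ and $\lambda=1+\xi$, their span is that of
$$\lambda-1,\qquad\lambda^{w+2}-1,\qquad2\lambda^{w+1}-\lambda^w-1.$$
The matrix of their first three derivatives at $\lambda=1$ has determinant $-4w(w+1)(w+2)\neq0$. As in Proposition 3, the map $s\mapsto(c_1,c_2)$ is therefore a bijection onto the pairs with $c_1(0)=1/2$.

It remains to bound the space of cocycles. At a common zero of the $\Delta_m$, at most one $a_i$ is nonzero. So the $\Delta_m$ have no common factor in length at least $3$. In length $2$, the multiples of $\Delta_1=-2ab$ have codimension $1$. In the notation of §4.2, this gives $\dim\mathcal Z\le d$.

Coboundaries of fields in $I$ span a space of dimension $d-2$, since the kernel is $\mathbb CK_{w-1}$. So the quotient has dimension at most $2$, and the two reciprocal cocycles span it. This is Proposition 4 for every $w\geq1$. The induction of §5 now shows that each deformation is equivalent to exactly one $\mathcal H(s)$. ∎

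## References

* [ABLR] A. Arsie, A. Buryak, P. Lorenzoni, P. Rossi, *Flat F-manifolds, F-CohFTs, and integrable hierarchies*, arXiv:2012.05332.
* [AL] A. Arsie, P. Lorenzoni, *Flat F-manifolds, Miura invariants and integrable systems of conservation laws*, arXiv:1709.10300.
* [ALM1] A. Arsie, P. Lorenzoni, A. Moro, *On integrable conservation laws*, arXiv:1401.1166.
* [ALM2] A. Arsie, P. Lorenzoni, A. Moro, *Integrable viscous conservation laws*, arXiv:1301.0950.
* [BR] A. Buryak, P. Rossi, *Deformations of the Riemann hierarchy and the geometry of $\overline{\mathcal M}_{g,n}$*, arXiv:2504.02079.
* [BT] A. Buryak, M. Troshkin, *An application of the nonlinear reciprocal transformations in the theory of DR hierarchies*, arXiv:2310.10150.
* [CKS] G. Carlet, R. Kramer, S. Shadrin, *Central invariants revisited*, J. Éc. polytech. Math. 5 (2018).
* [CPS] G. Carlet, H. Posthuma, S. Shadrin, *Deformations of semisimple Poisson pencils of hydrodynamic type are unobstructed*, J. Differential Geom. 108 (2018).
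* [DLYZ] B. Dubrovin, S.-Q. Liu, D. Yang, Y. Zhang, *Hodge integrals and tau-symmetric integrable hierarchies of Hamiltonian evolutionary PDEs*, arXiv:1409.4616.
* [DLZ1] B. Dubrovin, S.-Q. Liu, Y. Zhang, *On Hamiltonian perturbations of hyperbolic systems of conservation laws I*, Comm. Pure Appl. Math. 59 (2006).
* [DLZ2] B. Dubrovin, S.-Q. Liu, Y. Zhang, *Frobenius manifolds and central invariants for the Drinfeld–Sokolov bihamiltonian structures*, Adv. Math. 219 (2008).
* [DLZ3] B. Dubrovin, S.-Q. Liu, Y. Zhang, *Bihamiltonian cohomologies and integrable hierarchies II: the tau structures*, Comm. Math. Phys. 361 (2018).
* [HI] F. Hernández Iglesias, *A proof of the Hodge universality conjecture at nonzero dispersion*, arXiv:2609.11469.
* [KM] Y. Kodama, A. Mikhailov, *Obstacles to asymptotic integrability*, in Algebraic Aspects of Integrable Systems, Birkhäuser, 1997.
* [KMGZ] M. Kruskal, R. Miura, C. Gardner, N. Zabusky, *Korteweg–de Vries equation and generalizations V*, J. Math. Phys. 11 (1970).
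* [LRYZ] S.-Q. Liu, P. Rossi, D. Yang, Y. Zhang, *On a class of integrable deformations of the integrable hierarchy of topological type associated to a semisimple Frobenius manifold*, arXiv:2511.06984.
* [LZ] S.-Q. Liu, Y. Zhang, *On quasi-triviality and integrability of a class of scalar evolutionary PDEs*, J. Geom. Phys. 57 (2006).
* [MSS] A. Mikhailov, A. Shabat, V. Sokolov, *The symmetry approach to classification of integrable equations*, in What is Integrability?, Springer, 1991.
* [SW] J. Sanders, J. P. Wang, *On the integrability of homogeneous scalar evolution equations*, J. Differential Equations 147 (1998).
* [SZ] F. Smirnov, A. Zamolodchikov, *On space of integrable quantum field theories*, Nuclear Phys. B 915 (2017).
* [Ts] S. Tsarev, *The geometry of Hamiltonian systems of hydrodynamic type. The generalized hodograph method*, Math. USSR Izv. 37 (1991).
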